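\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\md}{\mathrm{md}}

\begin{document}

\title[Finite magnetization at the Yang--Lee edge]
{Finite magnetization at the Yang--Lee edge of the Ising model in five and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nearest neighbor Ising ferromagnet on $\ZZ^d$ at any temperature above the critical one. We prove that the fraction of Lee--Yang zeros within distance $\eps$ of the edge of the gap is $O(\eps^{3d/(2d+4)})$. Thus the edge exponent is at least $(d-4)/(2d+4)$, and for $d\geq5$ the magnetization stays finite at the edge. The same bound holds for the monomer-dimer model.
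\end{abstract}

\maketitle

\section{Introduction}

The partition function of the Ising model on a finite set $\Lambda\subset\ZZ^d$, with free boundary conditions, inverse temperature $\beta>0$ and magnetic field $h$, is
$$
Z_\Lambda(h)=\sum_{s\in\{\pm1\}^\Lambda}\exp\Big(\beta\sum_{\{j,k\}\subset\Lambda,\ |j-k|=1}s_js_k+h\sum_{j\in\Lambda}s_j\Big).
$$
By the theorem of Lee and Yang \cite{LY} all its zeros are imaginary, so that $Z_\Lambda(i\theta)$ is a constant times $\prod_{k=1}^{|\Lambda|}\sin(\theta_k-\theta)$ with $\theta_k\in(0,\pi)$. As $\Lambda$ increases to $\ZZ^d$ along cubes, the empirical distribution of the $\theta_k$ converges weakly to a probability measure $\rho$, the Lee--Yang measure. It is symmetric about $\pi/2$.

Throughout we assume $\beta<\beta_c(d)$, where $\beta_c(d)$ is the critical inverse temperature. Then the zeros leave a gap. More precisely, Jiang and Newman \cite[Theorem~1 and Corollary~1]{JN}, building on \cite{CJN}, proved that there is $\theta_c>0$ such that
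\begin{equation}\label{eq-gap}
Z_\Lambda(h)\neq0\qquad\text{for all finite $\Lambda\subset\ZZ^d$ and all } |h|<\theta_c,
\end{equation}
and that $\theta_c$ is the radius of the largest disc around $0$ in which the free energy is analytic. Hence $\theta_c\leq\pi/2$ is the smallest point of the support of $\rho$. It is called the Yang--Lee edge. Inside the gap the infinite volume magnetization $m(h)$ and the susceptibility $m'(h)$ are given by
\begin{equation}\label{eq-m}
m(i\theta)=i\int\cot(\vartheta-\theta)\,\rho(d\vartheta),\qquad
m'(i\theta)=\int\frac{\rho(d\vartheta)}{\sin^2(\vartheta-\theta)},\qquad|\theta|<\theta_c .
\end{equation}

The density of zeros is expected to behave like $(\vartheta-\theta_c)^\sigma$, with an exponent $\sigma$ that depends only on $d$. The sign of $\sigma$ decides whether the magnetization diverges at the edge. It does diverge for $d=1$, where $\sigma=-1/2$ \cite{LY}. Kortman and Griffiths \cite{KG} found from series expansions that $\sigma$ is negative in two dimensions and positive in three. Fisher \cite{F2} related the edge to a $\varphi^3$ field theory and predicted $\sigma=1/2$ for $d\geq6$, and Cardy \cite{Ca} obtained $\sigma=-1/6$ for $d=2$ from conformal invariance. Numerical values for $d=3,4,5$ are about $0.08$, $0.26$ and $0.40$ \cite{BP}. So the magnetization at the edge should be finite exactly when $d\geq3$.

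Apart from solvable cases such as the spherical model \cite{KF}, little of this picture has been proved. The rigorous works \cite{CJN,JN,BCS} concern the position of the edge. The description of the zeros in \cite{BBCKK} needs low temperature, where there is no gap. The recent paper \cite{Wa} takes the power law at the edge as its starting point. To our knowledge, the literature contains no proof that the magnetization is finite at the edge for any $d$ and any $\beta\in(0,\beta_c)$. Here we prove this for every $d\geq5$ and every $\beta\in(0,\beta_c)$. The argument has no small parameter, and it covers $d=5$, which lies below the predicted upper critical dimension. Set
\begin{equation}
\sigma_d:=\frac{d-4}{2d+4}=\frac12-\frac{3}{d+2}\,.
\end{equation}
All constants $c,C>0$ depend only on $d$ and $\beta$, and may change from line to line.

\begin{theorem}\label{th-main}
Let $d\geq1$ and $0<\beta<\beta_c(d)$.
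\begin{enumerate}[{\rm (i)}]
\item For all $\eps>0$ one has $\rho([\theta_c,\theta_c+\eps])\leq C\eps^{1+\sigma_d}$.
\item If $d\geq5$, then $m(i\theta_c):=\lim_{\theta\uparrow\theta_c}m(i\theta)$ is finite and
$$
|m(i\theta_c)-m(i\theta)|\leq C(\theta_c-\theta)^{\sigma_d}\qquad\text{for } 0\leq\theta<\theta_c .
$$
The Taylor series of $m$ at $h=0$ converges absolutely on the closed disc $|h|\leq\theta_c$.
\item If $d=4$, then $|m(i\theta)|\leq C\log\frac{\theta_c}{\theta_c-\theta}$ for $0\leq\theta<\theta_c$.
\end{enumerate}
\end{theorem}

The monomer-dimer model is expected to have the same edge exponent \cite{BP}. Its zeros are described by the matching measure $\rho_\md$ of $\ZZ^d$, which is the spectral measure at the root of the tree of self-avoiding paths from the origin \cite{Go,ACH}. This measure is even and is known to have no atoms \cite{ACH,BM}. Let $E_c$ be the largest point of its support. At dimer activity $t>-E_c^{-2}$ the density of covered sites is $\int ty^2(1+ty^2)^{-1}\rho_\md(dy)$.

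\begin{theorem}\label{th-md}
For $d\geq1$ and $\eps>0$ one has $\rho_\md([E_c-\eps,E_c])\leq C\eps^{1+\sigma_d}$. If $d\geq5$, the density of covered sites has a finite limit as $t\downarrow-E_c^{-2}$.
\end{theorem}

\begin{remark}
{\rm We do not prove that the zeros have a density or that $\sigma$ exists. The theorems give $\sigma\geq\sigma_d$ whenever it does. For $d=1,\ldots,5$ the values of $\sigma_d$ are $-\frac12,-\frac14,-\frac1{10},0,\frac1{14}$. The bound is exact for $d=1$ and tends to the predicted value $\frac12$ as $d\to\infty$. It does not settle the two remaining cases of the prediction. For $d=4$ it excludes a power divergence of the magnetization but not a logarithmic one, and for $d=3$ the sign of $\sigma$ remains open.}
\end{remark}

Both theorems follow from an upper bound on the susceptibility.

\begin{theorem}\label{th-chi}
Let $d\geq1$ and $0<\beta<\beta_c(d)$. For $0\leq\theta<\theta_c$ and $0<\eta\leq\frac12$,
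$$
m'(i\theta)\leq C(\theta_c-\theta)^{\sigma_d-1},\qquad
\int\frac{\rho_\md(dy)}{(E_c+\eta-y)^2}\leq C\eta^{\sigma_d-1}.
$$
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{th-main} and \ref{th-md}]
For $\eps\leq\theta_c$, formula \eqref{eq-m} gives
$$
\rho([\theta_c,\theta_c+\eps])\leq4\eps^2\,m'(i(\theta_c-\eps)).
$$
This proves (i), which is trivial for larger $\eps$. The estimates in (ii) and (iii) follow by integrating $m'(i\theta)>0$. By the symmetry of $\rho$ and the partial fraction expansion of $\sin^{-2}$,
$$
m'(i\theta)=\int\sum_{k\geq0}\Big(\frac1{(\vartheta+k\pi-\theta)^2}+\frac1{(\vartheta+k\pi+\theta)^2}\Big)\rho(d\vartheta).
$$
So $-i\,m(i\theta)$ has non-negative Taylor coefficients in $\theta$, and the last claim of (ii) follows by monotone convergence. The bound on $\rho_\md$ is obtained in the same way as (i). For $d\geq5$ it implies $\int(E_c^2-y^2)^{-1}\rho_\md(dy)<\infty$, which gives the finite limit of the density.
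\end{proof}

Let us describe the proof of Theorem~\ref{th-chi}. Both partition functions are matching polynomials. The susceptibility $\chi$ at distance $\eta$ from the edge is then a sum of squared Green's functions over self-avoiding paths. We show that the mean length of these paths is $O(\eta^{-1/2})$. This is an estimate of Combes--Thomas type \cite{CT}, with the square root rate known near band edges \cite{BCH}. An identity for pairs of disjoint paths turns the length bound into a lower bound $r\approx(\chi\sqrt\eta)^{1/2}$ for the distance over which the derivative of the Green's function keeps its size. The spectral theorem bounds the total square sum of this derivative, which forces $\chi r^d\leq C\eta^{-2}$. Such a comparison of spectral weight and volume is familiar from Guarneri's bound \cite{Gu}.

The main new ingredients are the identity for two paths (Proposition~\ref{prop-two}), which extends the Christoffel--Darboux formula of Heilmann and Lieb \cite{HL}, and a triangle inequality that follows from its symmetry (Proposition~\ref{prop-chain}).

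Section~\ref{sec-graphs} sets up the matching polynomials and Section~\ref{sec-rec} derives the path identities. The triangle inequality is proved in Section~\ref{sec-chain} and the length bound in Section~\ref{sec-length}. They are combined in Section~\ref{sec-concl}. Appendix~\ref{app} contains a lemma from function theory.

\section{The matching polynomials}\label{sec-graphs}

Let $G=(V,E)$ be a finite graph with edge weights $w_e>0$ and a variable $x_v$ at each vertex. Its matching polynomial is
$$
\mu(G)=\sum_{M}\ \prod_{e\in M}(-w_e)\prod_{v\text{ not covered by }M}x_v ,
$$
where $M$ runs over the sets of pairwise disjoint edges. For $S\subset V$ let $G-S$ be the graph with the vertices of $S$ deleted, and write $S+v$ for $S\cup\{v\}$. Where $\mu(G)\neq0$ we put
$$
R(S):=\frac{\mu(G-S)}{\mu(G)},\qquad g_v:=R(\{v\}).
$$

Let $\Lambda$ be a cube with more than one site. For each model we define a graph $G$ and a set $O\subset V$ of \emph{terminals}. Each vertex of $G$ will belong to a site of $\Lambda$. Except in Lemma~\ref{lem-one} and Proposition~\ref{prop-two}, the variables are set to
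\begin{equation}\label{eq-z}
x_a=z\quad\text{for } a\in O,\qquad x_v=0\quad\text{for } v\notin O .
\end{equation}

For the monomer-dimer model, $G$ is $\Lambda$ with its nearest neighbor edges, all weights are $1$, and $O=V$. By Godsil's theorem \cite{Go} (see \cite[Section~2]{ACH}), $g_a(z)=\int(z-y)^{-1}\nu_a(dy)$, where $\nu_a$ is the spectral measure at the root of the tree of self-avoiding paths in $\Lambda$ starting at $a$. The moments of $\nu_a$ count closed walks in this tree. They are therefore bounded by those of $\rho_\md$, and converge to them as $\dist(a,\Lambda^c)\to\infty$. In particular $\nu_a$ is supported in $[-E_c,E_c]$. Since $\frac{d}{dz}\log\mu(G)=\sum_{a\in O}g_a$, this interval contains all zeros of $\mu(G)$.

For the Ising model we use a variant of Fisher's construction \cite{F1}. Replace each site $j$ by a cycle of nodes. The cycle consists of $2d$ \emph{field nodes} and of one \emph{bond node} for each neighbor of $j$ in $\Lambda$, arranged so that no two of its bond nodes are adjacent. For each lattice bond join the two corresponding bond nodes, and attach a leaf to each field node. The leaves are the terminals. We call the edges of this graph \emph{links}. Put $t_e=\tanh\beta$ for the links that come from lattice bonds and $t_e=1$ for all others.

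Every node now has degree three. The graph $G$ is obtained by replacing each node by a triangle, with one of the three links attached to each corner. Triangle edges have weight $1$, and a link $e$ has weight $w_e=1/t_e$. Every vertex $u$ of $G$ lies on exactly one link, whose other end we denote by $u'$.

\begin{prop}\label{prop-ising}
Let $z=\tan\frac{\theta}{2d}$, and let $\langle\,\cdot\,\rangle$ be the Ising expectation in $\Lambda$ at $h=i\theta$.
\begin{enumerate}[{\rm (i)}]
\item $\mu(G)$ is a non-zero constant times $(\cos\frac\theta{2d})^{-2d|\Lambda|}Z_\Lambda(i\theta)$.
\item For a triangle vertex $u$ and a terminal $a$ belonging to the site $j$,
$$
g_u+w_{uu'}\,g_{u'}=i\langle s_j\rangle,\qquad(1+z^2)g_a-z=i\langle s_j\rangle .
$$
\end{enumerate}
\end{prop}

\begin{proof}
Put a spin on each node and each terminal, with the weight
$$
\omega(s)=\prod_{\text{links }e=\{n,n'\}}(1+t_es_ns_{n'})\prod_{a\in O}(1+izs_a).
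$$
It vanishes unless all spins belonging to the same site agree. In that case it is a constant times $(\cos\frac\theta{2d})^{-2d|\Lambda|}$ times the Ising weight. For a set $F$ of links let $\ell(F)$ be the number of terminals it touches, and let $t(F)=(iz)^{\ell(F)}\prod_{e\in F}t_e$. Expanding the products shows that the uniform average of $\omega(s)$ is the sum of $t(F)$ over all $F$ with even degree at every node. For a node $n$, the average of $s_n\omega(s)$ is the sum of $t(F)$ over all $F$ whose degree is odd at $n$ and even at the other nodes.

A matching $M$ of $G$ contributes to $\mu(G)$ only if it covers all triangle vertices. Then it contains one or three links at each triangle, and its links determine it. Taking for $F$ the set of links not in $M$ thus gives a bijection onto the sets with even degree at every node. As $2|M|=|V|-\ell(F)$, the contribution of $M$ is $\kappa\,t(F)$, where $\kappa=(-1)^{|V|/2}\prod_et_e^{-1}$. This proves (i).

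Let $n$ be the node of $u$. The same map sends the contributing matchings of $G-u$ bijectively to the sets $F$ that contain $uu'$ and have $n$ as their only odd node. For a matching of $G-u'$, take for $F$ the set of unused links other than $uu'$. This gives the sets that do not contain $uu'$ and have $n$ as their only odd node. In both cases $2|M|=|V|-1-\ell(F)$, so the contributions are $i\kappa\,t(F)$ and $i\kappa\,t(F)/w_{uu'}$, respectively. This proves the first formula of (ii).

Since $a$ is a leaf, we have $1=zg_a-R(\{a,a'\})$ and $g_{a'}=zR(\{a,a'\})$. So the second formula is the first one with $u=a'$.
\end{proof}

From now on the two models are treated together. We set
$$
(x_-,x_+):=
\begin{cases}
(-E_c-1,\,-E_c)&\text{for the monomer-dimer model},\\
\big(-\tan\frac{\theta_c}{2d},\,\tan\frac{\theta_c}{2d}\big)&\text{for the Ising model}.
\end{cases}
$$
By the above and \eqref{eq-gap}, $\mu(G)$ has no zeros in $(x_-,x_+)$, whatever the cube $\Lambda$. We will work at the real point
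\begin{equation}\label{eq-x}
x=x_+-\eta,\qquad0<\eta\leq\tfrac12(x_+-x_-).
\end{equation}
In view of Proposition~\ref{prop-ising}~(ii), we attach to each vertex a positive measure on $V$:
\begin{equation}\label{eq-p}
p_a:=\delta_a\quad\text{for } a\in O,\qquad p_u:=\delta_u+w_{uu'}\delta_{u'}\quad\text{for } u\notin O .
\end{equation}

\section{Recursions on the tree of paths}\label{sec-rec}

Paths are oriented and self-avoiding, and may consist of a single vertex. For a path $P$ let $|P|$ be the number of its vertices, $w(P)$ the product of its edge weights, and $P^-$ the path without its last vertex. In arguments of $R$ a path stands for its vertex set. We define
$$
\psi(P):=\sqrt{w(P)}\,R(P),\qquad\psi(P_1,P_2):=\sqrt{w(P_1)w(P_2)}\,R(P_1\cup P_2),
$$
the latter for vertex-disjoint paths. The numbers $\psi(P)$ are the Green's functions from the root of Godsil's tree of paths. All that we need is the recursion
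\begin{equation}\label{eq-rec}
R(S)=x_uR(S+u)-\sum_{v\notin S+u}w_{uv}R(S+u+v),\qquad u\notin S,
\end{equation}
where $w_{uv}=0$ if $uv$ is not an edge.

For the next two statements the variables $x_v$ are arbitrary. A tilde denotes evaluation at a second point $\wt x_v=x_v+\tau_v$. We assume that $\mu(G)\neq0$ at both points. The following lemma is the Christoffel--Darboux formula of \cite{HL}. For complex conjugate points it is the conservation of current that one gets by taking imaginary parts in the Green's function recursion on a tree, cf.\ \cite{ASW} and \cite[Appendix~A]{Sad}.

\begin{lemma}\label{lem-one}
For $u\notin S$,
$$
R(S+u)\wt R(S)-R(S)\wt R(S+u)=\sum_{b}\tau_b\sum_{P:u\to b\text{ in }G-S}w(P)R(S\cup P)\wt R(S\cup P).
$$
\end{lemma}

\begin{proof}
Denote the left side by $J(S,u)$. Inserting \eqref{eq-rec} for $R(S)$ and $\wt R(S)$ gives
$$
J(S,u)=\tau_uR(S+u)\wt R(S+u)+\sum_{v\notin S+u}w_{uv}J(S+u,v).
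$$
Iterate this equation.
\end{proof}

Write $\partial_v=\partial/\partial x_v$. Taking $S=\emptyset$ and $\tau\to0$ yields
\begin{equation}\label{eq-K}
K(u,v):=\sum_{P:u\to v}\psi(P)^2=-\partial_vg_u .
\end{equation}
For $u\neq v$ the right side equals $g_ug_v-R(\{u,v\})$. The analogue of $K$ for two paths is
$$
X(u,v\,|\,a,b):=\sum_{P_1:u\to a,\ P_2:v\to b}\psi(P_1,P_2)^2+\sum_{P_1:u\to b,\ P_2:v\to a}\psi(P_1,P_2)^2 ,
$$
where both sums run over vertex-disjoint pairs. It vanishes if $u=v$ or $a=b$. Reversing the paths shows
\begin{equation}\label{eq-sym}
X(u,v\,|\,a,b)=X(a,b\,|\,u,v).
\end{equation}

\begin{prop}\label{prop-two}
For all $u,v,a,b\in V$,
\begin{equation}\label{eq-two}
X(u,v\,|\,a,b)=K(u,a)K(v,b)+K(u,b)K(v,a)-2\sum_{P:u\to v}\partial_a\psi(P)\,\partial_b\psi(P).
\end{equation}
\end{prop}

\begin{proof}
For $u=v$ both sides vanish, by \eqref{eq-K}. Let $u\neq v$, and let $\mathcal P$ be the set of paths that start at $u$ and avoid $v$. For $P\in\mathcal P$ with last vertex $a(P)$ set
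$$
I(P):=w(P)\big[R(P+v)\wt R(P^-)-R(P^-+v)\wt R(P)\big].
$$
Apply \eqref{eq-rec} at the vertex $a(P)$ to $\wt R(P^-)$ and to $R(P^-+v)$. Only in the first case can $a(P)$ be matched with $v$. Therefore
$$
I(P)=\tau_{a(P)}w(P)R(P+v)\wt R(P)-w(P)w_{a(P)v}R(P+v)\wt R(P+v)+\sum_{P'}I(P'),
$$
where $P'$ runs over the extensions of $P$ by one step within $\mathcal P$. Put $L:=\sum_{P:u\to v}\psi(P)\wt\psi(P)$. The sum over $\mathcal P$ telescopes and gives
$$
R(\{u,v\})-g_v\wt g_u+L=\sum_{P\in\mathcal P}\tau_{a(P)}w(P)R(P+v)\wt R(P).
$$
Add to this the equation obtained by exchanging the two points, in which $\tau$ is replaced by $-\tau$. On the left use $R(\{u,v\})=g_ug_v-K(u,v)$, and on the right use Lemma~\ref{lem-one} with $S=P$ and starting vertex $v$. The result is
\begin{multline*}
(g_u-\wt g_u)(g_v-\wt g_v)-\sum_{P:u\to v}\big(\psi(P)-\wt\psi(P)\big)^2\\
=\sum_{a,b}\tau_a\tau_b\sum_{P_1:u\to a,\ P_2:v\to b}\psi(P_1,P_2)\,\wt\psi(P_1,P_2).
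\end{multline*}
Comparing the terms of second order in $\tau$ gives \eqref{eq-two}.
\end{proof}

We return to the substitution \eqref{eq-z}, and write $\psi_z$ when the value of $z$ matters. For $a\in O$, Lemma~\ref{lem-one} reads
\begin{equation}\label{eq-CD}
g_a(z)-g_a(\wt z)=(\wt z-z)\sum_{P:a\to O}\psi_z(P)\psi_{\wt z}(P).
\end{equation}
Let $\im z>0$ and $\wt z=\bar z$. Keeping only the path with one vertex, we get $-\im g_a\geq|g_a|^2\im z$, and so $|g_a|\leq1/\im z$. Hence, for both models, the rational function $g_a$ has the form $\int(z-y)^{-1}\nu_a(dy)$ with a positive measure $\nu_a$ on $\RR$ of mass at most $1$. This measure gives no mass to $(x_-,x_+)$. It also follows that $\mu(G)$ has only real zeros, and \eqref{eq-CD} becomes
\begin{equation}\label{eq-spec}
\sum_{P:a\to O}\psi_z(P)\psi_{\wt z}(P)=\int\frac{\nu_a(dy)}{(z-y)(\wt z-y)} .
\end{equation}

Unless another argument is indicated, all quantities are now evaluated at the point $z=x$ of \eqref{eq-x}. There $K\geq0$ and $X\geq0$. We extend $K$ and $X$ linearly in each argument from vertices to positive measures $p,q$ on $V$, and define
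$$
\chi(p):=\sum_{a\in O}K(a,p),\qquad W(p,q):=\frac12\sum_{a,b\in O}X(p,q\,|\,a,b).
$$
By \eqref{eq-K}, $\chi(u)=-\frac d{dz}g_u$ for every vertex $u$. For terminals, $\chi(a)=\int(x-y)^{-2}\nu_a(dy)\leq\eta^{-2}$.

\begin{lemma}\label{lem-count}
For $u,v\in O$ one has $W(u,v)\leq\chi(u)\chi(v)$, and
$$
\sum_{v\in O}\big(\chi(u)\chi(v)-W(u,v)\big)\leq\eta^{-2}\chi(u).
$$
\end{lemma}

\begin{proof}
Summing \eqref{eq-two} over $a,b\in O$ gives
$$
\chi(u)\chi(v)-W(u,v)=\sum_{P:u\to v}\Big(\frac d{dz}\psi(P)\Big)^2 .
$$
Differentiate \eqref{eq-spec} in $z$ and $\wt z$. This shows that the sum of the right side over $v\in O$ equals $\int(x-y)^{-4}\nu_u(dy)$, which is at most $\eta^{-2}\chi(u)$.
\end{proof}

\section{A triangle inequality}\label{sec-chain}

For positive measures $p,q$ with $\chi(p),\chi(q)>0$ let
$$
D(p,q):=\sqrt{\frac{W(p,q)}{\chi(p)\chi(q)}}\,.
$$
Lemma~\ref{lem-count} limits the number of terminals $v$ for which $\chi(v)$ is large and $D(u,v)$ is small. We will find many such terminals by passing from $u$ to $v$ in single steps.

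\begin{prop}\label{prop-chain}
Let $n\geq1$, and let $q_0,\ldots,q_n$ be positive measures on $V$ with $\chi(q_k)>0$. Then
$$
D(q_0,q_n)\leq8\sum_{k=1}^nD(q_{k-1},q_k).
$$
\end{prop}

\begin{proof}
By homogeneity we may assume $\chi(q_k)=1$. Then the functions $\phi_k(a):=\sqrt{K(a,q_k)}$ are non-negative unit vectors in $\ell^2(O)$. Abbreviate $X_{kl}(a,b)=X(q_k,q_l\,|\,a,b)$ and $\lambda=\sum_kD(q_{k-1},q_k)$.

Fix $a,b\in O$. Let $\xi_k$ be the real vector with entries $\sum_uq_k(u)\,\partial_u\psi(P)$, indexed by the paths $P:a\to b$. By \eqref{eq-sym} we can apply \eqref{eq-two} with the two pairs of vertices exchanged. This gives
\begin{equation}\label{eq-lorentz}
X_{kl}(a,b)=\phi_k(a)^2\phi_l(b)^2+\phi_l(a)^2\phi_k(b)^2-2\langle\xi_k,\xi_l\rangle .
\end{equation}
Since $X_{kk}\geq0$, we have $\|\xi_k\|\leq\phi_k(a)\phi_k(b)$. Consequently
\begin{align}
X_{kl}(a,b)&\geq\big(\phi_k(a)\phi_l(b)-\phi_l(a)\phi_k(b)\big)^2,\label{eq-lower}\\
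X_{kl}(a,b)&\leq2\phi_k(a)^2\phi_l(b)^2+2\phi_l(a)^2\phi_k(b)^2.\label{eq-upper}
\end{align}
Suppose that $\phi_k(a)>0$ for all $k$. With the standard basis $e_0,\ldots,e_n$ of $\RR^{n+1}$, consider the points
$$
\Big(\frac{\xi_k}{\phi_k(a)^2}\,,\ \frac{\sqrt{\phi_k(a)^2\phi_k(b)^2-\|\xi_k\|^2}}{\phi_k(a)^2}\;e_k\Big)
$$
of a Euclidean space. By \eqref{eq-lorentz}, the distance between the points with indices $k\neq l$ is $\sqrt{X_{kl}(a,b)}/(\phi_k(a)\phi_l(a))$. Hence
\begin{equation}\label{eq-tri}
\sqrt{X_{0n}(a,b)}\leq\sum_{k=1}^n\frac{\phi_0(a)\phi_n(a)}{\phi_{k-1}(a)\phi_k(a)}\sqrt{X_{k-1,k}(a,b)} .
\end{equation}

It remains to control the quotients. Summing \eqref{eq-lower} over $a$ and $b$ gives
$$
D(q_{k-1},q_k)^2\geq1-\langle\phi_{k-1},\phi_k\rangle^2\geq\tfrac12\|\phi_k-\phi_{k-1}\|^2 .
$$
So the function $\phi_*:=\sum_k|\phi_k-\phi_{k-1}|$ satisfies $\|\phi_*\|^2\leq2\lambda^2$. Let $A$ be the set of $a\in O$ with $\phi_*(a)<\frac12\phi_0(a)$.

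For $a\in A$ all $\phi_k(a)$ lie between $\frac12\phi_0(a)$ and $\frac32\phi_0(a)$, so the quotients in \eqref{eq-tri} are at most $6$. Minkowski's inequality gives
$$
\frac12\sum_{a\in A,\ b\in O}X_{0n}(a,b)\leq36\lambda^2 .
$$
For $a\in O\setminus A$ we have $\phi_0(a)\leq2\phi_*(a)$ and $\phi_n(a)\leq3\phi_*(a)$. Then \eqref{eq-upper} gives
$$
\frac12\sum_{a\in O\setminus A,\ b\in O}X_{0n}(a,b)\leq\sum_{a\in O\setminus A}\big(\phi_0(a)^2+\phi_n(a)^2\big)\leq26\lambda^2 .
$$
Together, $D(q_0,q_n)^2\leq62\lambda^2$.
\end{proof}

A single step can be estimated because two paths that start at neighboring vertices join to form one path.

\begin{lemma}\label{lem-edge}
The measures \eqref{eq-p} satisfy
$$
\sum_{uv\in E}W(p_u,p_v)\leq C\sum_{a\in O}\ \sum_{P:a\to O}|P|\,\psi(P)^2 .
$$
\end{lemma}

\begin{proof}
For any edge $uv$, joining the two paths gives
\begin{equation}\label{eq-join}
X(u,v\,|\,a,b)=\frac1{w_{uv}}\sum_{P:a\to b\text{ using }uv}\psi(P)^2 .
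\end{equation}
This proves the lemma for the monomer-dimer model. For the Ising model it takes care of the links $uu'$, because $p_u$ and $p_{u'}$ are supported on $\{u,u'\}$ and $X(v,v\,|\,a,b)=0$ for all $v$.

Now let $T=\{u_1,u_2,u_3\}$ be a triangle. It suffices to show that for $v_1\in\{u_1,u_1'\}$, $v_2\in\{u_2,u_2'\}$ and $a,b\in O$,
\begin{equation}\label{eq-triangle}
X(v_1,v_2\,|\,a,b)\leq C\sum_{P:a\to b\text{ meeting }T}\psi(P)^2 .
\end{equation}
Let $P_1,P_2$ be disjoint paths from $v_1,v_2$ to the terminals $a,b$, in either order. The path $P_1$ cannot use the link $u_2u_2'$, and it can use $u_1u_1'$ only as its first step. As it ends outside $T$, it can enter $T$ only in its first step. The same holds for $P_2$.

Let $P_1^\circ,P_2^\circ$ be the parts of these paths after their last vertex in $T$; a path that avoids $T$ is kept whole. They start at two different vertices $u_k'$ and $u_l'$. Let $n$ be the third index and put $S=P_1^\circ\cup P_2^\circ\cup T$. By the previous paragraph,
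$$
P_1^\circ\cup P_2^\circ\subset P_1\cup P_2\subset S+u_n' .
$$
A contributing matching of $G-P_1-P_2$ must cover the remaining vertices of $T$, and it can do so only with edges of $T$ or with the link $u_nu_n'$. Therefore $R(P_1\cup P_2)$ is a linear combination, with bounded coefficients, of $R(S)$ and, if $u_n'\notin S$, of $R(S+u_n')$.

The paths $P_1^\circ$ and $P_2^\circ$ can be joined to a path from $a$ to $b$ in two ways. The route $u_ku_nu_l$ gives the vertex set $S$. The route $u_ku_l$ gives $S\setminus\{u_n\}$, and if $u_n'\notin S$, then $R(S\setminus\{u_n\})=-w_{u_nu_n'}R(S+u_n')$ by \eqref{eq-rec}. All edge weights lie in $[1,\coth\beta]$. So $\psi(P_1,P_2)^2$ is at most $C$ times the sum of $\psi(P)^2$ over these two paths. Each such path arises from a bounded number of pairs $(P_1,P_2)$. This proves \eqref{eq-triangle}.
\end{proof}

\section{The length of the paths}\label{sec-length}

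Fix $a\in O$ and set
$$
M_k(z):=\sum_{P:a\to O,\ |P|\geq k}|\psi_z(P)|^2 .
$$
By \eqref{eq-spec}, $M_1(z)=\int|z-y|^{-2}\nu_a(dy)$. In particular $M_1(x)=\chi(a)$.

\begin{lemma}\label{lem-decay}
For every compact subset $\mathcal K$ of the open upper half plane, $M_k(z)\leq Ce^{-ck}M_1(z)$ for all $z\in\mathcal K$. The constants may depend on $\mathcal K$, but not on $\Lambda$ or $a$.
\end{lemma}

\begin{proof}
It suffices to show that for $k\geq3$,
\begin{equation}\label{eq-step}
M_{k+12}\leq C\,(M_k-M_{k+12}).
\end{equation}
Let $P$ be any path starting at $a$. Lemma~\ref{lem-one}, with $S=P^-$ and the points $z,\bar z$, gives
\begin{equation}\label{eq-flux}
\sum_{P':a\to O\text{ beginning with }P}|\psi_z(P')|^2\leq\frac{w(P)\,|R(P)R(P^-)|}{\im z},
\end{equation}
where in this proof $R$ is evaluated at $z$. For the monomer-dimer model we sum this over all $P$ with $|P|=k+1$. We obtain $M_{k+1}\leq C(M_k-M_{k+2})$, and hence \eqref{eq-step}.

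For the Ising model, call the triangles that replace field nodes field triangles. A path $P'$ between two terminals passes through each triangle at most once, since a passage uses two of its three links. Its first and last triangles are field triangles, and it never visits three other triangles in a row. So it enters a field triangle at least once in every nine steps. If $|P'|\geq k+12$, then $P'$ therefore begins with a path $P$ such that $k\leq|P|\leq k+8$ and the last step of $P$ enters a field triangle.

Denote this triangle by $\{u_1,u_2,u_3\}$, where $u_1$ is the last vertex of $P$ and $b=u_3'$ is a terminal. The vertices $u_2,u_3,b$ do not lie on $P$. Let $P_{\rm s}$ and $P_{\rm l}$ be the extensions of $P$ by $u_3,b$ and by $u_2,u_3,b$, respectively. Then \eqref{eq-rec} gives
$$
R(P)=-R(P_{\rm s})-zR(P_{\rm l}),\qquad R(P^-)=R(P_{\rm l})-zR(P_{\rm s}).
$$
Thus the right side of \eqref{eq-flux} is at most $C(|\psi_z(P_{\rm s})|^2+|\psi_z(P_{\rm l})|^2)$. The paths $P_{\rm s}$ and $P_{\rm l}$ end in $O$, their lengths lie in $[k,k+11]$, and each of them determines $P$. Summing over $P$ proves \eqref{eq-step}.
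\end{proof}

\begin{prop}\label{prop-length}
For every $a\in O$,
$$
\sum_{P:a\to O}|P|\,\psi_x(P)^2\leq C\eta^{-1/2}\chi(a).
$$
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem-app} to the measure $\nu_a$ and to the vector $f(z)$ with entries $\psi_z(P)$, where $P:a\to O$ and $|P|\geq k$. By Lemma~\ref{lem-decay} we can take $t=\max(ck-C,0)$. Hence $M_k(x)\leq Ce^{-ck\sqrt\eta}\chi(a)$. Summation over $k\geq1$ gives the claim.
\end{proof}

\section{Conclusions}\label{sec-concl}

So far no homogeneity of the lattice has been used. It enters through the next lemma. With $x$ as in \eqref{eq-x}, define
$$
\chi:=
\begin{cases}
\displaystyle\int\frac{\rho_\md(dy)}{(x-y)^2}&\text{for the monomer-dimer model},\\[3mm]
\displaystyle\frac{2d}{1+x^2}\,m'(i\theta),\quad x=\tan\frac{\theta}{2d},&\text{for the Ising model}.
\end{cases}
$$

\begin{lemma}\label{lem-hom}
Fix $x$ and assume $\chi\geq16$. There is $L_0$, depending on $x$ but not on $\Lambda$, such that $\chi/8\leq\chi(p_u)\leq2\chi$ for every vertex $u$ whose site has distance at least $L_0$ from $\Lambda^c$.
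\end{lemma}

\begin{proof}
For the monomer-dimer model this follows from the weak convergence of $\nu_u$ to $\rho_\md$ noted in Section~\ref{sec-graphs}.

For the Ising model and real $h>0$, Griffiths' inequalities show that $\langle s_j\rangle$ increases with $\Lambda$ and tends to $m(h)$ as $\dist(j,\Lambda^c)\to\infty$. These fields correspond to $z=-i\tanh\frac h{2d}$. By their integral representation, the functions $g_a$, $a\in O$, are locally bounded on $(\CC\setminus\RR)\cup(x_-,x_+)$, uniformly in $a$ and $\Lambda$. By Proposition~\ref{prop-ising}~(ii) the same holds for $\langle s_j\rangle$. Vitali's theorem now gives convergence on this whole domain, together with the derivatives. So for a triangle vertex $u$ belonging to $j$,
$$
\chi(p_u)=-\frac d{dz}\,i\langle s_j\rangle\Big|_{z=x}\longrightarrow\chi\qquad\text{as }\dist(j,\Lambda^c)\to\infty .
$$
Choose $L_0$ so that these numbers lie in $[\chi/2,2\chi]$.

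For a terminal $a$ we have $\delta_a\leq p_{a'}$, and $g_a^2=K(a,a)\leq\chi(a)$. As $|x|\leq1$, Proposition~\ref{prop-ising}~(ii) gives
$$
\chi(a)\leq\chi(p_{a'})=(1+x^2)\chi(a)-2xg_a+1\leq3\chi(a)+2 .
$$
For $\chi\geq16$ this implies $\chi/8\leq\chi(a)\leq2\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-chi}]
The measure $\rho_\md$ is even, and in the Ising case $\eta\geq(\theta_c-\theta)/(2d)$ and $m'(i\theta)\leq\chi$. So it suffices to prove $\chi\leq C\eta^{\sigma_d-1}$ for both models. Since $\eta$ is bounded, we may assume $\chi\geq16$. We fix $\eta$ and take $\Lambda$ large, depending on $\eta$.

All terminals satisfy $\chi(a)\leq\eta^{-2}$. By Lemma~\ref{lem-hom}, all but $o(|\Lambda|)$ of them satisfy $\chi(a)\leq2\chi$. Hence Lemma~\ref{lem-edge} and Proposition~\ref{prop-length} give
\begin{equation}\label{eq-energy}
\sum_{uv\in E}W(p_u,p_v)\leq C\eta^{-1/2}\chi\,|\Lambda| .
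\end{equation}

Choose a terminal $a_j$ belonging to each site $j$. For $r>0$, to be fixed below, let $\Lambda_r$ be the set of sites at distance more than $L_0+r$ from $\Lambda^c$. Let $y\in\ZZ^d$ with $0<|y|_1\leq r$, and fix a shortest lattice path from $0$ to $y$. For $j\in\Lambda_r$, join $a_j$ to $a_{j+y}$ by a path $\gamma_j$ in $G$ whose vertices belong to sites of the translate of this lattice path by $j$. Each $\gamma_j$ has at most $Cr$ edges, and each edge of $G$ lies on at most $Cr$ of the $\gamma_j$. Proposition~\ref{prop-chain}, Lemma~\ref{lem-hom} and the Cauchy--Schwarz inequality give
$$
D(a_j,a_{j+y})^2\leq\frac{Cr}{\chi^2}\sum_{uv\in\gamma_j}W(p_u,p_v).
$$
With \eqref{eq-energy} we obtain
\begin{equation}\label{eq-D}
\sum_{j\in\Lambda_r}D(a_j,a_{j+y})^2\leq\frac{C_1r^2}{\chi\sqrt\eta}\,|\Lambda|,
\end{equation}
where $C_1$ depends only on $d$ and $\beta$. This also holds for $y=0$, where the left side vanishes.

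Now choose $r^2=\chi\sqrt\eta/(4C_1)$, and take $\Lambda$ so large that $|\Lambda_r|\geq\frac34|\Lambda|$. For $j\in\Lambda_r$, Lemmas~\ref{lem-count} and \ref{lem-hom} give
$$
\frac\chi8\sum_{|y|_1\leq r}\big(1-D(a_j,a_{j+y})^2\big)\leq\eta^{-2}.
$$
We sum over $j\in\Lambda_r$ and use \eqref{eq-D}. The result is
$$
\frac{\chi}{16}\,\#\{y\in\ZZ^d:|y|_1\leq r\}\leq\eta^{-2}.
$$
For every $r>0$ this ball contains at least $cr^d$ points. Thus $\chi^{1+d/2}\eta^{d/4}\leq C\eta^{-2}$, that is,
$$
\chi\leq C\eta^{-(d+8)/(2d+4)}=C\eta^{\sigma_d-1}.
$$
\end{proof}

\appendix

\section{Transfer of an estimate to the edge of a gap}\label{app}

The following is a weighted form of the classical two-constants theorem.

\begin{lemma}\label{lem-app}
Let $x_-<x_+$ and $\Omega=(\CC\setminus\RR)\cup(x_-,x_+)$. There are a compact subset $\mathcal K$ of the open upper half plane and $c>0$, depending only on $x_\pm$, with the following property. Let $\nu$ be a finite positive measure on $\RR\setminus(x_-,x_+)$, and let $M(z)=\int|z-y|^{-2}\nu(dy)$. Let $f:\Omega\to\CC^n$ be holomorphic, with $\|f\|^2\leq M$ on $\Omega$ and $\|f\|^2\leq e^{-t}M$ on $\mathcal K$ for some $t\geq0$. Then, for $x$ and $\eta$ as in \eqref{eq-x},
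$$
\|f(x)\|^2\leq2^{12}e^{-ct\sqrt\eta}M(x).
$$
\end{lemma}

\begin{proof}
We may assume $f(x)\neq0$. The map $z(\zeta)=x_-+(x_+-x_-)/(1+\zeta^2)$ sends the right half plane conformally onto $\Omega$. We have $x=z(\zeta_0)$ with $\sqrt{\eta/(x_+-x_-)}\leq\zeta_0\leq1$. Let $B$ be the closed disc of radius $1$ around $\zeta_1=2-2i$, and put $\mathcal K=z(B)$. The disc $B$ lies in the interior of the half plane $H=\{\re\zeta\geq\zeta_0/2\}$.

For real $y\notin(x_-,x_+)$, the numbers $y-x_+$ and $y-x_-$ do not have opposite signs. With $p=|y-x_+|^{1/2}$ and $q=|y-x_-|^{1/2}$ it follows that
$$
|y-z(\zeta)|=\frac{|q\zeta+ip|\,|q\zeta-ip|}{|1+\zeta^2|}.
$$
For $\zeta\in H$ we have $|\zeta-\zeta_0|\leq|\zeta|$ and $|q\zeta\pm ip|\geq q\re\zeta$, so
$$
\frac{|q\zeta_0\pm ip|}{|q\zeta\pm ip|}\leq1+\frac{|\zeta-\zeta_0|}{\re\zeta}\leq\frac{4|\zeta|}{\zeta_0}.
$$
Also $|1+\zeta^2|\leq|1+\zeta|^2$. Therefore $M(z(\zeta))\leq2^8|\zeta/\zeta_0|^4|1+\zeta|^4M(x)$ on $H$. Hence the subharmonic function
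$$
U(\zeta):=\log\frac{\|f(z(\zeta))\|^2}{2^8\,|\zeta/\zeta_0|^4\,|1+\zeta|^4\,M(x)}
$$
satisfies $U\leq0$ on $H$ and $U\leq-t$ on $B$.

The function $\gamma(\zeta)=\log|\zeta-\zeta_0+\bar\zeta_1|-\log|\zeta-\zeta_1|$ is harmonic on $H\setminus B$. It vanishes on $\partial H$ and at infinity, and it is at most $\log5$ on $\partial B$. The maximum principle gives $U\leq-t\gamma/\log5$ on $H\setminus B$. Finally,
$$
\gamma(\zeta_0)=\frac12\log\frac{8}{8-4\zeta_0+\zeta_0^2}\geq\frac{3\zeta_0}{16},
$$
and evaluating $U$ at $\zeta_0$ proves the lemma.
\end{proof}

\end{document}
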